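\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{defn}[equation]{Definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{thmI}{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\B{{\mathcal B}}
\newcommand\ord{\operatorname{ord}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}

\begin{document}

\title[The subspace theorem without $\varepsilon$]
{The product form of the subspace theorem \\
over function fields holds without $\varepsilon$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Subspace theorem, Hermite--Pad\'e approximation,
Littlewood's problem, harmonic maps, Euclidean buildings}
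\subjclass[2020]{Primary: 11J61, 11J87; Secondary: 41A21, 58E20}

\begin{abstract}
In this paper, Schmidt's subspace theorem over the function field
of a complex curve is proved, in its product form, with
$\varepsilon=0$. This amounts to a bound for twisted heights which
is uniform over all systems of weights. It follows that linearly
independent algebraic power series have bounded Hermite--Pad\'e
defect over all multi-indices, and that they always violate the
analogue of Littlewood's conjecture. The proof compares harmonic
maps to the buildings attached to a family of absolute values.
\end{abstract}

\maketitle

\section{Introduction}

The subspace theorem bounds the proximity of a point $s$ of
$\mathbb P^{r-1}$ to finitely many hyperplanes by $r+\varepsilon$
times the height of $s$. It was proved for number fields by Schmidt
(\cite{Sch}). For function fields of characteristic zero, the case
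$r=2$ is due to Uchiyama (\cite{Uc}). Higher dimensional results
were obtained by the Chudnovskys (\cite{CC}) and Osgood (\cite{Os})
in their work on a problem of Kolchin (\cite{Ko}), and an effective
subspace theorem was given by Wang (\cite{Wa}).

If the hyperplanes have constant coefficients, a Wronskian argument
needs no $\varepsilon$. The problem is whether $\varepsilon$ can be
removed in general. Its first case is the conjecture of Gonchar and
the Chudnovskys that the diagonal Pad\'e approximants of an
algebraic function have bounded blocks. Aptekarev and Yattselev
(\cite{AY1,AY2}) proved that conjecture for branch points in
general position. In higher dimension, bounds without $\varepsilon$
for all multi-indices are classical for special functions, such as
the perfect systems of Mahler (\cite{Ma}; see also \cite{RW}). The
problem is solved in this paper for every $r$ and for arbitrary
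hyperplanes.

Let $X$ be a compact Riemann surface with function field $K$. For a
non-zero $s\in K^r$ put $\ord_v s=\min_i\ord_v s_i$ and
$h(s)=-\sum_{v\in X}\ord_v s$.

\begin{thmI}[Subspace theorem]\label{thm:A}
Let $S\subset X$ be finite. For each $v\in S$ let
$\ell_{v,1},\dots,\ell_{v,r}$ be independent linear forms on $K^r$.

Then there exist a constant $C$ and finitely many proper subspaces
of $K^r$ such that every $s$ outside them satisfies
$$
\sum_{v\in S}\sum_{i=1}^r\big(\ord_v\ell_{v,i}(s)-\ord_v s\big)
\,\le\, r\,h(s)+C .
$$
\end{thmI}

\begin{thmI}[Algebraic power series]\label{thm:B}
\leavevmode
\begin{enumerate}
\item[a)] Let $f_0,\dots,f_m\in\C[[x]]$ be algebraic and linearly
independent over $\C(x)$. There is a constant $C$ such that
$$
\ord_0(P_0f_0+\dots+P_mf_m)\,\le\, d_0+\dots+d_m+C
$$
for all $d_0,\dots,d_m\ge0$ and all polynomials $P_i$, not all
zero, with $\deg P_i\le d_i$.
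\item[b)] Let $1,f_1,\dots,f_m\in\C((1/x))$ be algebraic and
linearly independent over $\C(x)$, and put
$|f|=e^{-\ord_\infty f}$. There is a constant $c>0$ such that
$$
|Q|\cdot|Qf_1-P_1|\cdots|Qf_m-P_m|\,\ge\, c
$$
for all polynomials $Q\ne0,P_1,\dots,P_m$.
\end{enumerate}
\end{thmI}

Davenport and Lewis (\cite{DL}) showed that Littlewood's conjecture
fails for some power series, and Baker (\cite{Ba}) gave exponential
examples. Part b) says that it fails for every independent
algebraic tuple.

Both theorems follow from a bound for twisted heights, in the
setting of Faltings--W\"ustholz (\cite{FW}) and Evertse--Ferretti
(\cite{EF}). When an $\varepsilon$ is allowed, one reduces to
finitely many rays in the space of weights. That reduction is not
available here, and the essential point is that our bound
(Theorem~\ref{thm:twisted}) is uniform over all weights.

In \S3 we attach to each system of weights a harmonic map to a
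building of norms. Its spectral curve plays the role of Nuttall's
surface (\cite{Nu}). We use the theory of Gromov--Schoen,
Korevaar--Schoen and Breiner--Dees--Mese (\cite{GS,KS,BDM}), and
the idea of non-critical paths of Katzarkov, Noll, Pandit and
Simpson (\cite{KNPS}). We show that finitely many apartments
suffice for all weights. The bases of these apartments degenerate
at finitely many points of $X$. At distance $e^{-\lambda}$ from
such a point we use instead the building of the absolute value
$e^{-\lambda\ord}$, and \S4 shows that the harmonic map depends on
$\lambda$ in a uniformly Lipschitz way. In \S5 these maps are
assembled into a family of complex norms whose negative curvature
has bounded mass. The theorems are deduced in \S6.

\section{Preliminary results}

\subsection{Weights}\label{sec:weights}

We may assume that $S\neq\emptyset$. Let $V$ be the space of linear
forms on $K^r$, with standard basis $X_1,\dots,X_r$. A system of
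weights is a family $w=(w_{v,i})$ of real numbers, with $v\in S$
and $1\le i\le r$. For $v\notin S$ we set $\ell_{v,i}=X_i$ and
$w_{v,i}=0$. For $s\neq0$ define
$$
\delta_w(s)\,:=\,\sum_{v\in X}\min_i
\big(\ord_v\ell_{v,i}(s)-w_{v,i}\big).
$$
A set $I$ used as an index denotes the sum (of numbers) or the
exterior product (of vectors) over $I$. If a subspace $W\subset V$
has Pl\"ucker coordinates $p_{v,I}$ in the basis $\ell_v$, its
degree and slope are
$$
\deg W=\sum_{v\in S}\min\{w_{v,I}\,:\,p_{v,I}\ne0\},\qquad
\mu(W)=\frac{\deg W}{\dim W}.
$$
This is the degree for the filtrations by the subspaces
$\langle\ell_{v,i}:w_{v,i}\ge t\rangle$, which are inherited by
subspaces and quotients.

Recall from \cite{FW} that there is a unique largest subspace $V_1$
of maximal slope, and that $V$ is semistable when $V_1=V$. Let
$\mu_{\min}(V)$ be the least slope of a quotient of $V$. The space
$V_1$ is semistable, and $\mu_{\min}(V/V_1)=\mu_{\min}(V)$ if
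$V_1\ne V$. Semistability is preserved by field extensions, by the
Nullstellensatz and the uniqueness of $V_1$.

\begin{defn}\label{def:adm}
The system $w$ is admissible if $V$ is semistable of degree $0$,
and $\sum_{v\in S}w_{v,I_v}\neq0$ whenever the sets $I_v$ have a
common cardinality $j$ with $0<j<r$.
\end{defn}

In that case every proper non-zero subspace, over any extension of
$K$, has negative degree.

\subsection{Buildings of norms}

Let $k$ be either $K$ with the trivial absolute value, or the field
$\C(\{x\})$ of convergent Laurent series with
$|g|_\lambda=e^{-\lambda\ord g}$, $\lambda\ge0$. For a $k$-space
$V$ of dimension $r$, let $\B(V)$ be the set of functions
$y=\log\|\cdot\|$ of the form
$$
y\Big(\sum g_ie_i\Big)=\max_i\big(\log|g_i|+y(e_i)\big)
$$
for some basis $e$, which is then called orthogonal. The norms with
a given orthogonal basis form an apartment $\simeq\R^r$.

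We recall some standard facts (\cite{GI,Pa}). Two points $y,y'$ lie
in a common apartment. The numbers $y'(e_i)-y(e_i)$, ordered as
$\sigma_1\ge\dots\ge\sigma_r$, do not depend on it. The distance
$d(y,y')=(\sum\sigma_i^2)^{1/2}$ makes $\B(V)$ a complete CAT(0)
Euclidean building. Every ultrametric norm equivalent to one in
$\B(V)$ belongs to $\B(V)$.

A point $y$ induces norms on duals and exterior powers, also
denoted by $y$. The functions $y\mapsto y(\omega)$ are convex, and
$$
f_j(y,y')\,:=\,\sigma_1+\dots+\sigma_j\,=\,
\max_{0\ne\omega\in\wedge^jV}\big(y'(\omega)-y(\omega)\big).
$$
Complementary subspaces with Pl\"ucker vectors $\omega,\omega'$ are
orthogonal if and only if
$y(\omega\wedge\omega')=y(\omega)+y(\omega')$.

\begin{lem}\label{lem:lists}
\leavevmode
\begin{enumerate}
\item Let $\epsilon_\alpha$ be finitely many functionals spanning
$V^*$. Every norm $\max_\alpha(\log|\epsilon_\alpha|+c_\alpha)$ has
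an orthogonal basis dual to a subset of them.
\item Given two bases $e,e'$, there is a finite list of bases,
independent of $\lambda$, such that any $y$ in the apartment of $e$
and any $y'$ in that of $e'$ have a common orthogonal basis in the
list.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), take $r$ functionals maximizing
$\log|\det|+\sum c_\alpha$ and apply Cramer's rule. For (2), write
$e_i=\sum h_{im}e'_m$ and choose $(i,m)$ maximizing
$\log|h_{im}|+y'(e'_m)-y(e_i)$. Replace $e'_m$ by $e_i$, and
$e_{i'}$ by $e_{i'}-(h_{i'm}/h_{im})e_i$ for $i'\ne i$. Both bases
remain orthogonal. They now share a vector, and their other vectors
span the same hyperplane. Repeat the process there. There are only
finitely many sequences of pivots.
\end{proof}

\subsection{Harmonic maps}

We use the following properties of harmonic (locally energy
minimizing) maps $U$ from a Riemann surface to $\B(V)$.

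\begin{enumerate}
\item[(H1)] On a compact surface with smooth boundary, the
Dirichlet problem with Lipschitz data has a unique solution, and it
is continuous up to the boundary (\cite{KS,Se}).
\item[(H2)] Convex functions of $U$ and distances between harmonic
maps are subharmonic, and $\Delta d^2(U,y)\ge2|\nabla U|^2$. On a
smaller disc, the Lipschitz constant of $U$ is at most a constant
times the square root of the energy, hence at most a constant times
$\sup d(U,y)$ (\cite{GS,KS}).
\item[(H3)] Outside a closed singular set of Hausdorff dimension
$0$, the map $U$ locally takes values in one apartment
(\cite{BDM}, Theorem~1.1).
\end{enumerate}
Local finiteness is not required in (H3). The apartments of
\cite{BDM} may come from bases over the completion of $k$, but
their bounded subsets lie in apartments in our sense.

In a local apartment the coordinates $u_i=U(e_i)$ are harmonic
functions. The holomorphic forms $\phi_i=2\partial u_i$ will be
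called the \emph{sheets} of $U$. Their symmetric functions do not
depend on the apartment. They are locally bounded, so they extend
holomorphically across the singular set. That set is also removable
for Lipschitz subharmonic functions.

Along a path $\gamma$, the numbers $\re\phi_i(\gamma')$ are the
speeds of the sheets. Let $S_j$ be the sum of the $j$ largest ones.
The next lemma is a variant of the statements on non-critical paths
in \cite{KNPS}.

\begin{lem}\label{lem:path}
Let $\gamma$ be a piecewise smooth path from $a$ to $b$ avoiding
the singular set. Suppose that a continuously varying set of $j$
sheets is strictly faster than the others along $\gamma$.
\begin{enumerate}
\item One has $f_j(U(a),U(b))=\int_\gamma S_j$.
\item Let $W,W'$ have dimensions $j,r-j$ and Pl\"ucker vectors
$\omega,\omega'$. Suppose that $U(\omega)$ and $U(\omega')$
increase along $\gamma$ by $\int S_j$ and $\int(S_r-S_j)$. Then
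$V=W\oplus W'$ is orthogonal at all interior points of $\gamma$.
\end{enumerate}
In particular, (2) applies to the spans of the first $j$ and the
last $r-j$ vectors of a common orthogonal basis of $U(a)$ and
$U(b)$, ordered like the $\sigma_i$.
\end{lem}

\begin{proof}
In a local apartment $U(\omega)=\max_J(\log|\omega_J|+u_J)$. Let
$I$ be the set of fast sheets. The right derivative of $U(\omega)$
is at most $S_j$, with equality exactly when the term $I$ attains
the maximum. Once this happens, that term is afterwards the only
maximal one. The description by the derivative does not depend on
the apartment, so the property persists to the end of $\gamma$.
Taking $\omega=e_I$ in the first apartment proves (1).

In (2), the term $I$ of $\omega$ must be maximal at all times, and
so it is the only maximal one at interior points. Reversing time,
the same holds for the complementary term of $\omega'$. Hence
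$U(\omega\wedge\omega')=U(\omega)+U(\omega')$.
\end{proof}

We shall apply the lemma to families of paths sweeping out an open
set. Almost all of them avoid the singular set, and orthogonality
extends to the whole open set by continuity. The restriction of $U$
to $W$ is then harmonic, and its sheets are the $j$ fast ones.

\subsection{Uniformity}

Our estimates have to be uniform in $w$ and $\lambda$. A quantity
is bounded if every sequence of data has a subsequence along which
it is bounded. From \S\ref{sec:necks} on we therefore work with a
sequence of data, omit its index, and pass to subsequences freely.

The word \emph{fixed} means independent of the index. The positive
constants $C,c$, and those implied by $O(\cdot)$, are fixed. An
object taken from a finite list may be assumed fixed. A positive
quantity may be assumed to be bounded or to tend to infinity.

\section{Harmonic maps attached to a system of weights}

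Let $w$ be admissible. Fix $p\in X$ and a local parameter $x\in K$
at $p$, so that $K\subset k=\C(\{x\})$. For $\lambda>0$ let
$\B_\lambda$ be the building of $V\otimes k$ for
$|\cdot|_\lambda$. Let $\B_0$ be the building of $V$ for the
trivial absolute value on $K$; it does not depend on $p$.

\subsection{Existence}

Let $x_v$ be a local parameter at $v$. Since $\deg V=0$, there is a
harmonic function $H$ on $X-S$ equal to
$(\sum_iw_{v,i})\log|x_v|+O(1)$ near each $v\in S$. Near $v$, give
the $\ell_{v,i}$ the values $w_{v,i}\log|x_v|$ and declare them
orthogonal. Extend this to a locally Lipschitz map on $X-S$. Adding
a scalar function, we obtain $U^0:X-S\to\B_\lambda$ with
$U^0(\det)=H$, where $\det=X_1\wedge\dots\wedge X_r$. The added
function is bounded and harmonic near $S$.

A \emph{solution} is a harmonic map $U:X-S\to\B_\lambda$ with
$U(\det)=H$ and $\sup d(U,U^0)<\infty$. This supremum is allowed to
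depend on $w$ and $\lambda$.

\begin{lem}\label{lem:sub}
Let $Y:X-S\to\B_\lambda$ be locally Lipschitz, with
$\sup d(Y,U^0)<\infty$ and with $Y(\ell)$ subharmonic for every
$\ell\ne0$. Then $Y$ is a solution up to an additive constant.
\end{lem}

\begin{proof}
On a closed disc let $U$ be the harmonic map with the boundary
values of $Y$. In a local apartment of $U$ one has
$f_1(U,Y)=\max_i(Y(e_i)-u_i)$. This function is therefore
subharmonic, and $Y\le U$. As $U(\det)$ is harmonic, $Y(\det)$ is
subharmonic. So $Y(\det)-H$ is bounded and subharmonic on $X-S$,
hence constant. Then $Y(\det)=U(\det)$ on the disc, which together
with $Y\le U$ gives $Y=U$.
\end{proof}

The following proof adapts the method of Uhlenbeck--Yau and Simpson
(\cite{UY,Si}).

\begin{prop}
A solution exists for every $\lambda\ge0$.
\end{prop}

\begin{proof}
Let $U_T$ be the harmonic map on the complement of the discs
$|x_v|<e^{-T}$ with the boundary values of $U^0$. Then
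$U_T(\det)=H$. Put $D_T=\max d(U_T,U^0)$. Since $U^0$ is harmonic
near $S$, the maximum is attained in a compact set independent of
$T$.

Suppose that $D_T\to\infty$ along a sequence, and fix
$y\in\B_\lambda$. By (H2), a subsequence of $d(U_T,y)/D_T$
converges locally uniformly to a subharmonic function which attains
its maximum $1$. The limit is thus identically $1$. By (H2) again,
on compact sets the energy of $U_T$ is $o(D_T^2)$ and its Lipschitz
constant is $o(D_T)$.

At a base point the numbers $\sigma_i(U^0,U_T)$ have sum $0$, so
$\sigma_j-\sigma_{j+1}\ge cD_T$ for some $j$. Take an ordered
common orthogonal basis there, and put
$\omega'_T=e_1\wedge\dots\wedge e_j$ and
$\omega_T=e_{j+1}\wedge\dots\wedge e_r$. The identity of
$\wedge^jV$ is the coordinate projector onto $\omega'_T$ plus an
operator whose norm from $U^0$ to $U_T$ is smaller by a factor
$e^{-cD_T}$. The projector still dominates on any given compact set
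when $T$ is large. There
$$
f_j(U^0,U_T)=U_T(\omega_T')+U^0(\omega_T)-H+\text{const}.
$$
The left side is non-negative, subharmonic near $S$, and zero on
the boundary circles. So its flux towards $S$ through the circles
$|x_v|=e^{-R}$ is $\le0$, for $R$ large. The total flux of
$U_T(\omega'_T)$ is $\ge0$ and that of $H$ is $0$. Hence the total
flux of $U^0(\omega_T)$ is $\le0$.

Scale $\omega_T$ so that its largest standard coordinate is $1$,
and assume that the absolute values of its coordinates in all the
bases $\ell_v$ converge. Bounded sequences of scalars, modulo those
tending to $0$ along a free ultrafilter, form a field containing
$K$. Over it $(\omega_T)$ defines a subspace $W$, whose non-zero
Pl\"ucker coordinates are those with non-zero limit. For $R$ large
and then $T$ large, the flux of $U^0(\omega_T)$ equals
$-2\pi\deg W>0$. This is a contradiction, so $D_T$ is bounded.

Now let $Y(\ell)$ be the limit of $U_T(\ell)$ along a free
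ultrafilter. By (H2) the convergence is locally uniform, and
Lemma~\ref{lem:sub} applies to $Y$.
\end{proof}

\subsection{Discs and necks}\label{sec:necks}

Let $U$ be a solution. By (H2), its gradient near $S$ is bounded in
the metric $|dx_v/x_v|$. So the $j$-th elementary symmetric
function of its sheets lies in the fixed finite dimensional space
$H^0(X,\Omega_X(S)^{\otimes j})$. In rational local coordinates,
sums and differences of sheets are therefore semialgebraic
functions of bounded complexity. In particular, along a segment or
a circle their real and imaginary parts change sign a bounded
number of times.

Let $\Sigma$ consist of $S$ and of the points where the number of
distinct sheets drops. Its cardinality is bounded.

We use the usual bubble decomposition, obtained by rescaling
successively at the clusters of $\Sigma$. It divides $X-\Sigma$
into a bounded number of \emph{necks} and \emph{thick pieces}. A
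neck is a round annulus whose modulus tends to infinity, or a
punctured disc. A thick piece converges after rescaling to a
connected compact surface with boundary, at positive distance from
the rescaled $\Sigma$. The same decomposition is available for any
larger set of bounded cardinality.

We write a neck, or a cover of it of bounded degree $n$, as
$$
\{\zeta=\tau+i\theta\,:\,0<\tau<L\}/\varpi\Z,\qquad
\varpi=2\pi i n,\qquad \varrho:=\min(\tau,L-\tau).
$$
On a neck the sheets are divided by $d\zeta$ and viewed as
functions. By $o(1)$ we mean a quantity which is arbitrarily small
once the index and $\varrho$ are large. To \emph{trim} a neck is to
remove collars of fixed length, which are added to the thick
pieces.

Let $g$ be a holomorphic function of bounded complexity without
zeros on a neck. Its argument has bounded variation on each circle
and each radial segment. So $\im(\log g-q\zeta)$ is single-valued
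and has bounded oscillation, for some fixed $q\in\frac1n\Z$. The
Fourier expansion then gives
\begin{equation}\label{eq:monomial}
g=\kappa\, e^{q\zeta}\big(1+O(e^{-\varrho/n})\big)
\quad\text{for }\varrho\ge1,\qquad \kappa\in\C^*.
\end{equation}

\begin{lem}\label{lem:disc}
If a coordinate disc avoids $\Sigma$, then a concentric disc,
smaller by a fixed factor, is mapped into one apartment. One may
take any apartment containing $U(a)$ and $U(b)$, for two suitable
points $a,b$.
\end{lem}

\begin{proof}
The argument of a non-zero difference of sheets is harmonic with
bounded oscillation, so it is nearly constant on a smaller disc.
There is thus a cone of directions, of fixed aperture, in which the
distinct sheets have distinct speeds in a constant order. Take
$a,b$ symmetric about the centre on the axis of this cone. Apply
Lemma~\ref{lem:path} to the broken lines from $a$ to $b$ through
the points near the centre. This splits $U$ into summands whose
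sheets are all equal. Each summand is a constant norm plus a scalar
function. The same description holds along the broken lines up to
their end points, so the chosen basis is orthogonal near the
centre.
\end{proof}

A \emph{twisted map} on a neck consists of a $k$-space $V'$, an
automorphism $M$ of $V'$, and a harmonic map $U'$ from the
universal cover to $\B(V')$ with
$$
U'(\zeta+\varpi)(\ell)=U'(\zeta)(M\ell).
$$
Its sheets will always be among those of a solution. It is
\emph{tame} if $V'$ and $M$ are fixed and if, over each bounded
range of $\theta$, its values lie in finitely many fixed
apartments.

A \emph{block structure} is a continuous partition of the sheets
into blocks, whose means are single-valued holomorphic functions
and are pairwise distinct at every point. We consider two kinds.
\begin{enumerate}
\item[(a)] \textsl{Exact case:} the sheets in each block coincide.
\item[(b)] \textsl{Coarse case:} the sheets in each block differ by
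$O(1)$, and the difference $g$ of two means satisfies $|g|\ge1$ and
$1/g=o(1)$.
\end{enumerate}
A neck avoiding $\Sigma$ has an exact structure on a cover of
degree $r!$. In the coarse case we allow the annulus to contain
points of $\Sigma-S$.

\begin{lem}\label{lem:split}
Let $(V',M,U')$ have a block structure with at least two blocks.
Assume that it is tame or that $L$ is finite. After trimming, there
exist a cyclic cover by boundedly many strips $\{\theta\in I_a\}$
with overlaps of fixed width, a partition of the blocks into at
least two groups $b$, and decompositions $V'=\bigoplus_bV_b^a$,
orthogonal on the strip $a$, with the following properties.
\begin{enumerate}
\item $V^a_b$ carries the sheets of the group $b$. The projections
$V_b^a\to V_b^{a+1}$ are isometries on the overlaps, so the
summands glue to twisted maps $U'_b$.
\item In the coarse case, the projections $V_b^a\to V_{b'}^{a+1}$
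with $b\ne b'$ have norm $O(e^{-A\varrho})$ on the overlaps, for
every fixed $A$.
\item If $U'$ is tame, the decompositions are fixed and the $U'_b$
are tame.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\bar\phi$ be the mean of one block, and apply
\eqref{eq:monomial} to its differences with the other means. Two
such differences with distinct exponents cannot have the same
modulus far from the ends. Otherwise their difference would have
distinct winding numbers on the two sides, and hence a zero. So one
monomial dominates on the trimmed neck, and
$$
\phi_i=\bar\phi+\kappa e^{q\zeta}\big(\gamma_i+o(1)\big),
$$
with $\kappa>0$ and fixed $\gamma_i\in\C$ which are constant on
blocks and not all equal. We distinguish three cases.

\textsl{Case $q\ne0$.} Group the sheets by $\gamma_i$. The
coordinate $\xi=\kappa e^{q\zeta}/q$ sends a given radial line into
a ray. Choose a unit $\nu\in\C$, not parallel to the ray, such that
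$\re(\gamma_i\nu)$ separates the groups. Let $|\xi|=R$ be at a
large fixed distance from the end where $|\xi|$ is large. This end
is not a puncture, because the sheets are bounded near a puncture.

Let $\xi_0$ lie in a thin sector about the ray, with $|\xi_0|/R$
small. The broken line $-R\nu,\ \xi_0,\ R\nu$ has direction close
to $\nu$. It stays in the region $c|\xi_0|\le|\xi|\le R$, on the
side of $\R\nu$ containing the ray. Lemma~\ref{lem:path} gives one
decomposition for all these $\xi_0$, that is, on a trimmed strip of
fixed width.

\textsl{Case $q=0$, with all $\im\gamma_i$ equal.} Group the sheets
by $\re\gamma_i$. Apply Lemma~\ref{lem:path} to nearly radial
broken lines joining two points near the two ends. If $L=\infty$,
let one end point tend to infinity. By tameness and
Lemma~\ref{lem:lists}, one decomposition occurs infinitely often.

\textsl{Case $q=0$, with the $\im\gamma_i$ not all equal.} Group
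the sheets by $\im\gamma_i$. Along a circle the groups have
distinct speeds. Put $J_j=\oint S_j$. If the $j$ fastest sheets
form a union of groups, then $2J_j>J_{j-1}+J_{j+1}$. The limit of
$f_j(U'(\zeta),U'(\zeta+m\varpi))/m$ as $m\to\infty$ is the sum of
the $j$ largest logarithms of absolute values of eigenvalues of
$M$. It is always at most $J_j$, and it equals $J_j$ for such a
$j$, by Lemma~\ref{lem:path}(1). So these absolute values have a
gap after the $j$-th one.

The field is henselian, so the gap gives an $M$-invariant
decomposition of $V'$. Lemma~\ref{lem:path}(2) shows that it is
orthogonal everywhere. We use it on all strips, and the projections
with $b\ne b'$ vanish.

In the first two cases let $\beta$ be the logarithm of the norm of
a non-zero projection with $b\ne b'$. Then $\beta\le0$ on the
overlap. Locally $\beta$ is a maximum of functions
$u_{i'}-u_i+\text{const}$ with $i\in b$ and $i'\in b'$. If $q\ne0$,
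it increases by at least $c\kappa e^{q\tau}$ along a suitable short
segment. If $q=0$, it increases at a rate at least $c\kappa$
towards one end. After shrinking the strips and trimming, we get
$\beta\le-c\kappa e^{q\tau}$ and $\beta\le-c\kappa\varrho$
respectively.

These projections are thus strict contractions, which gives (1). In
the coarse case $\kappa e^{q\tau}\ge ce^{|q|\varrho}$ if $q\neq0$,
and $\kappa\to\infty$ if $q=0$. This gives (2). Finally, (3)
follows from Lemma~\ref{lem:lists}.
\end{proof}

A \emph{chart} for $U$ is an open set together with a basis which
is orthogonal on it. A twisted map with a single exact block is a
constant norm plus a scalar function. So Lemma~\ref{lem:disc},
Lemma~\ref{lem:split} and induction on the rank give the following

\begin{cor}\label{cor:charts}
There is a number $B$, independent of $w$ and $\lambda$, such that
every compact subset of $X-\Sigma$ is covered by $B$ charts.

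If $U$ takes values in finitely many fixed apartments, then all of
$X-\Sigma$ is covered by boundedly many charts with fixed bases,
namely discs on the thick pieces and strips on the necks.
\end{cor}

\subsection{Finiteness}

\begin{thm}\label{thm:finite}
There is a finite set of bases of $V\otimes k$ such that, for every
admissible $w$ and every $\lambda\ge0$, some solution $U_\lambda$
takes values in their apartments. For $\lambda=0$ the bases lie in
$V$, and neither they nor $U_0$ depend on $p$.
\end{thm}

\begin{proof}
Take a solution and $B$ charts covering a compact subset of
$X-\Sigma$, with bases $e^a$ and coordinates $u_i^a$. Let
$P_\alpha$ be the entries of all the transition matrices between
the $e^a$, the $\ell_v$ and the standard basis. They are rational
functions on $\mathcal Z=X\times\mathrm{GL}_r^B$, and our bases
form a point of $\mathcal Z$ over the generic point of $X$. Given
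the $u^a_i$, the numbers $|P_\alpha|$ decide whether the charts
agree on overlaps. They also determine the distances to the norms
in the apartments of $\ell_v$ and of the standard basis. We keep
the $u^a_i$ and the $|P_\alpha|$, and change the bases.

If $\lambda=0$, choose once and for all one $K$-point for each
vanishing pattern of the $P_\alpha$ which occurs.

Let $\lambda>0$. Discarding finitely many fibres over $X$,
partition $\mathcal Z$ into finitely many smooth varieties on which
$x$ is invertible and each $P_\alpha$ is either zero or invertible.
Choose a smooth compactification over $X$ of each one, with simple
normal crossings boundary. Our $k$-point extends to an arc in one
of them. Its centre lies in a connected component of a boundary
stratum over $p$. Since $x$ has order one on the arc, it is a local
equation of exactly one boundary divisor through this stratum.

In each such component choose, once and for all, a point and a
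transversal polydisc with coordinates $x,t_1,\dots,t_l$ defining
the boundary. This gives bases $\tilde e^a$, from a finite list,
over the ring $R=\C\{x,t\}[1/xt_1\cdots t_l]$. For them each
non-zero $P_\alpha$ is $x^mt^\gamma$ times a unit of $\C\{x,t\}$.
Its order on the original arc is $m+\gamma\cdot\mathbf a$, where
$\mathbf a\in\Z_{>0}^l$ lists the contact orders of the arc.

Give $R$ the multiplicative absolute value
$$
\Big|\sum c_{m\gamma}x^mt^\gamma\Big|
=\max_{c_{m\gamma}\ne0}e^{-\lambda(m+\gamma\cdot\mathbf a)}.
$$
It extends $|\cdot|_\lambda$ and gives the $P_\alpha$ their
original absolute values. So the $\tilde e^a$ and $u^a_i$ define a
family of norms over the fraction field of $R$. Let $Y$ be its
restriction to $V\otimes k$. If
$\sum_\gamma t^\gamma\epsilon^a_{i\gamma}$ is the basis dual to
$\tilde e^a$, then
$$
Y(\ell)=\max_{i,\gamma}\big(u_i^a-\lambda\,\gamma\cdot\mathbf a
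+\log|\epsilon^a_{i\gamma}(\ell)|_\lambda\big).
$$
Up to one monomial factor, the elements
$t^\gamma\epsilon^a_{i\gamma}$ lie in the noetherian module
$\C\{x\}[t]^r$. Hence each $\epsilon^a_{i\gamma}$ is a
$\C\{x\}$-combination of the $\epsilon^a_{i\gamma'}$ with
$\gamma'\le\gamma$ and $\gamma'$ in a fixed finite set. The maximum
may be restricted to that set. By Lemma~\ref{lem:lists}(1), $Y$
takes values in a fixed finite union of apartments.

In both cases we have obtained a map $Y$ into such a union, with
all $Y(\ell)$ subharmonic. Its local Lipschitz constants and its
distance to $U^0$ are bounded independently of the compact set. Let
the compact set exhaust $X-\Sigma$ and take a limit by the
Arzel\`a--Ascoli theorem. The limit is Lipschitz near the points of
$\Sigma-S$, so it extends across them. Lemma~\ref{lem:sub}
concludes the proof.
\end{proof}

From now on $U_\lambda$ denotes such a solution. On a strip ending
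at $v\in S$ it stays in one apartment, at finite distance from
$U^0$. Comparing the growth of the $\sigma_i$ along a radius, we
get
\begin{equation}\label{eq:res}
\Big\{\re\lim_{x_v\to0}\frac{x_v\phi_i}{dx_v}\Big\}_i
=\{w_{v,i}\}_i\quad\text{as multisets.}
\end{equation}

\section{Dependence on the absolute value}

Let $U=U_\lambda$ and $U'=U_{\lambda'}$ belong to the same weights,
and put $\Lambda=1+|\lambda-\lambda'|$. For a fixed $g\in k^*$ one
has $\log|g|_\lambda=\log|g|_{\lambda'}+O(\Lambda)$.

\begin{thm}\label{thm:compare}
Let $e,e'$ be bases from a fixed finite set, with
$e_i=\sum_mh_{im}e'_m$. At every point where $e$ is orthogonal for
$U$ and $e'$ is orthogonal for $U'$, one has
$$
\log|h_{im}|_\lambda+U'(e'_m)-U(e_i)\,\le\,C\Lambda ,
$$
with $C$ independent of $w,\lambda,\lambda'$.
\end{thm}

\begin{proof}
Let $\Sigma$ now be the union of the sets attached to $U$ and $U'$.
Take a decomposition for it, and charts with fixed bases for both
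maps as in Corollary~\ref{cor:charts}. On the intersection of a
chart of $U$ with a chart of $U'$ write $e_I=\sum_Jh_{IJ}e'_J$ and
set
$$
F_j=\max_{|I|=|J|=j}\big(\log|h_{IJ}|_\lambda+u'_J-u_I\big).
$$
This is the function $f_j$ of two norms for $|\cdot|_\lambda$. A
change of either basis to another fixed orthogonal one alters it by
$O(\Lambda)$. Let $D_j$ be its supremum over all charts. It is
finite, because $U$ and $U'$ are solutions. Moreover $D_0=0$ and
$D_r=O(\Lambda)$. We must prove that $D=\max_jD_j$ is $O(\Lambda)$.
Suppose that $D/\Lambda\to\infty$.

Put $G=D/2r^2$ and choose $j$ maximizing $D_j+Gj^2$. Then $0<j<r$
and $2D_j-D_{j-1}-D_{j+1}\ge2G$. Set $\eta=\Lambda+D_j-F_j$.
Wherever $\eta\le G/10$ we have
\begin{equation}\label{eq:gap}
2F_j-F_{j-1}-F_{j+1}\ge G .
\end{equation}

\textsl{Step 1. A closed form on the region $\eta<G/10$.} Call one
of the finitely many vectors $\omega=e_I$ dominant at a point if
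$U'(\omega)-U(\omega)>D_j-G/2$ there. Let $(I,J)$ attain the
maximum $F_j$ at a point of the region. Then $e_I$ is dominant.

Let $\pi$ be the operator
$\omega\mapsto e'^*_J(\omega)e_I/h_{IJ}$. The entries of $1-\pi$
are $2\times2$ minors of $(h_{IJ})$ divided by the pivot. By
\eqref{eq:gap} their weighted logarithmic sizes are at most
$F_j-G$. All coefficients involved are fixed. So every dominant
$\omega$, from any chart, satisfies
$$
U'(\omega-\pi\omega)\le U(\omega)+D_j-G+O(\Lambda)<U'(\omega).
$$
Hence $U'(\omega)-U'(e_I)$ is constant near the point. The form
$\alpha'=dU'(\omega)$, for $\omega$ dominant, is therefore well
defined on the region. The transposed argument shows that
$\alpha''=dU(e'^*_J)$ is well defined too.

Both forms are locally differentials of subharmonic functions. Put
$\alpha=\alpha'+\alpha''$. On a path along which one pair $(I,J)$
attains $F_j$, the integral of $\alpha$ is the increment of $F_j$
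up to $O(\Lambda)$. On a radial segment of a neck, the difference
of two terms of $F_j$ has boundedly many intervals of monotonicity.
So the maximal pair changes a bounded number of times, and
\begin{equation}\label{eq:increment}
\int_a^b\alpha=F_j(b)-F_j(a)+O(\Lambda)
\end{equation}
for each radial segment contained in the region.

\textsl{Step 2. The region is all of $X-\Sigma$.} Each term of
$F_j$ is harmonic and at most $D_j$. By Harnack's inequality,
$\eta$ varies by a bounded factor on each thick piece and on each
part of a neck of length one. Call a thick piece low if
$\eta=O(\Lambda)$ on it. Cutting a neck in two if necessary, we may
assume that a low piece exists. Choose $T$ with
$T/\Lambda\to\infty$ and $T/G\to0$, and such that $T/\eta\to0$ on
the pieces which are not low.

Follow a neck from a low piece, with $\tau=0$ at that piece. Call
it an exit if it reaches a circle on which $\eta\ge T$. Up to the
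first such circle $\eta=O(T)$, so $\alpha$ is defined. The flux
$\Phi(\tau)=\oint\alpha(\partial_\tau)\,d\theta$ is non-decreasing
there. For an exit, \eqref{eq:increment} gives
$\int\Phi\,d\tau\le-2\pi T+O(\Lambda)$, and so $\Phi(0)<0$. For an
infinite neck which is not an exit, the integrals of $\Phi$ are
bounded, and so $\Phi\le0$ throughout. A finite neck which is not
an exit joins two low pieces.

Consider the union of the low pieces and of these last necks. The
total outward flux of $\alpha$ is non-negative, by subharmonicity.
Hence there are no exits, and every thick piece is low. It also
follows that $\alpha$ has zero divergence on all of $X-\Sigma$.

\textsl{Step 3. The contradiction.} The divergences of $\alpha'$
and $\alpha''$ are non-negative, so both vanish. Locally
$U'(\omega)$ is then harmonic, and it is a maximum of finitely many
functions $u'_J+\text{const}$. So it equals one of them. Thus
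$\alpha'$ is the real part of a holomorphic form on $X-\Sigma$
which is locally a sum of $j$ sheets of $U'$. This form extends to
$X$ with at most simple poles at $S$. By \eqref{eq:res} and the
residue theorem, $\sum_vw_{v,I_v}=0$ for some sets $I_v$ of
cardinality $j$. This contradicts Definition~\ref{def:adm}.
\end{proof}

\begin{cor}\label{cor:sheets}
Near $p$, at points whose distance to $\Sigma$ in the metric
$|dx/x|$ is bounded below, the multisets $\{x\phi_i/dx\}$ of $U$
and of $U'$ agree up to $O(\Lambda)$.
\end{cor}

\begin{proof}
By Lemmas~\ref{lem:disc} and~\ref{lem:lists}, both maps have charts
with fixed bases on a disc of fixed radius. Choose a permutation
$m(i)$ with $\prod_i|h_{i,m(i)}|_\lambda\ge|\det h|_\lambda$. The
harmonic functions $\log|h_{i,m(i)}|_\lambda+u'_{m(i)}-u_i$ are at
most $C\Lambda$, and their sum is at least $-C\Lambda$. So they are
$O(\Lambda)$, and so are their gradients at the centre.
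\end{proof}

\section{Norms with bounded curvature}

\subsection{Gauges}

A \emph{gauge} on a holomorphic vector bundle over a Riemann
surface is a continuous family of complex norms $N$, together with
a positive measure $\mathfrak m$ of locally bounded density, such
that
$$
\Delta\log N(s)\ge-\mathfrak m
$$
for every non-zero local holomorphic section $s$. The mass of
$\mathfrak m$ is its \emph{cost}.

Let $N_a$ be gauges on finitely many open sets, and let $\chi_a$ be
smooth functions on them. Suppose that, near each boundary point of
its domain inside the union, each $N_ae^{-\chi_a}$ is strictly
dominated by another one. Then $\max_aN_ae^{-\chi_a}$ is a gauge,
because a maximum of subharmonic functions is subharmonic. The
additional cost is at most $\sum\int|\Delta\chi_a|$. This
additional cost is bounded in the following three situations, where
$\chi$ denotes a cut-off function.
\begin{enumerate}
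\item[(G1)] The cover is fixed up to rescaling, and the ratios of
the gauges are bounded. Use $C\chi$.
\item[(G2)] Two annuli overlap in length comparable to $L$, and the
ratio is $e^{O(L)}$. Use $CL\,\chi(\tau/L)$.
\item[(G3)] The sets are strips with overlaps of fixed width, and
the ratios are $1+O(e^{-\tau})$. Use $Ce^{-\tau}\chi(\theta)$.
\end{enumerate}

Let $E$ be the trivial bundle on $X$ whose meromorphic sections
form $K^r$. If $e$ is a fixed basis orthogonal for $U_\lambda$ at a
point, define there the \emph{model norm}
$$
\|s\|_\lambda:=\max_i|e_i(s)|\,e^{-U_\lambda(e_i)},
$$
where the coefficients of $e_i$ are evaluated at the point. For
$\lambda>0$ this makes sense in a punctured neighbourhood of $p$.
On a chart where the basis is holomorphic and invertible, it is a
gauge of cost zero.

Put $t=-\log|x|$. For a fixed $g\in k^*$ and $x$ small,
\begin{equation}\label{eq:values}
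|g(x)|=|g|_\lambda\,e^{O(1+|t-\lambda|)}.
\end{equation}
Hence the model is independent of the basis up to a factor
$e^{O(1+|t-\lambda|)}$, and Theorem~\ref{thm:compare} gives
\begin{equation}\label{eq:models}
\|s\|_\lambda=\|s\|_{\lambda'}\,
e^{O(1+|t-\lambda|+|t-\lambda'|)}.
\end{equation}

\subsection{Gauges on necks}

We consider two positions of a neck.
\begin{enumerate}
\item[(a)] \textsl{Central case:} $x=e^{-\lambda-\zeta}$, or
$x=e^{-\lambda+\zeta}$ with $L\le\lambda$.
\item[(b)] \textsl{Lateral case:} $\lambda\to\infty$, and
$t-\lambda=O(1)$ on the disc bounded by the outer circle of the
neck. Either finite end may be taken as $\tau=0$.
\end{enumerate}
In both cases the factor in \eqref{eq:values} is $e^{O(1+\tau)}$.

A tame twisted map $(V',M,U')$ defines a holomorphic bundle on the
neck. Its sections are the holomorphic families of functionals with
$s(\zeta+\varpi)=s(\zeta)\circ M(x)$. It has a model norm, defined
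as above using a bounded range of $\theta$.

\begin{prop}\label{prop:neck}
Suppose that a tame twisted map has a coarse block structure. Then,
on $C\le\tau\le 3L/4-C$, its bundle has a gauge of bounded cost
whose ratio to the model is $e^{O(1+\tau)}$.
\end{prop}

\begin{proof}
We may pass to a cover of bounded degree, since a gauge descends by
taking the maximum over the deck group. We use induction on the
number of blocks.

Suppose that there is one block. Let $d=\dim V'$, and let $\Psi$ be
holomorphic with $\re\Psi=U'(\det)/d$. Then $U'-\re\Psi$ has
bounded Lipschitz constant. Let $y$ be its value at a point with
$\tau$ and $\theta$ bounded, and let $e$ be a fixed orthogonal
basis for $y$. Put
$$
\tilde s=\big(s(e_i)\,e^{-y(e_i)-\Psi}\big)_i\in\C^d .
$$
For bounded $\theta$, the ratio of $|\tilde s|$ to the model is
$e^{O(1+\tau)}$. The period of $\Psi$ is constant, so
$\tilde s(\zeta+\varpi)=\tilde M\tilde s(\zeta)$, where $\tilde M$
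is a constant multiple of a constant conjugate of $M(x)$. By
\eqref{eq:values}, $\|\tilde M^{\pm1}\|\le e^{C(1+\tau)}$.

After trimming, each eigenvalue of $\tilde M$ is $e^{m\zeta}$ times
a function with values in a small fixed disc in $\C^*$. In the
lateral case this holds with $m=0$, because $\tilde M$ is nearly
constant. In the central case it holds because the eigenvalues of
$M$ are Puiseux series, and on a cover we may assume that $m\in\Z$.

Let $P_m$ be the spectral projector for the exponent $m$. If
$\lambda\to\infty$, only one $m$ occurs, since all the eigenvalues
are comparable at $t=\lambda$. If $\lambda$ is bounded, $P_m$ is a
fixed polynomial in $M$ over $k$, and the scalar factor in
$\tilde M$ is bounded above and below. In both cases
$\|P_m\|\le e^{C(1+\tau)}$. Define
$$
Z(\zeta)=\sum_mP_m\exp\Big(-\frac{\zeta}{\varpi}
\log\big(e^{-m\zeta}\tilde M\big)
-\frac{m\zeta(\zeta-\varpi)}{2\varpi}\Big),
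$$
where the logarithm is taken on the image of $P_m$. Then
$Z(\zeta+\varpi)\tilde M=Z(\zeta)$.

For bounded $\theta$, Cauchy's formula writes each exponential, and
its inverse, as a polynomial of degree $<d$ in
$e^{-m\zeta}\tilde M$ with coefficients at most $e^{C(1+\tau)}$.
Here we use that $\re(\zeta^2/\varpi)=O(\tau)$. So $|Z\tilde s|$ is
the required gauge, and it has cost zero.

Suppose now that there are several blocks, and apply
Lemma~\ref{lem:split}. By induction the twisted maps $U'_b$ have
gauges $N_b$. On the strip $a$ put
$N^a(s)=\max_bN_b(s|_{V^a_b})$. On an overlap, $N^a$ and $N^{a+1}$
differ only through the projections with $b\neq b'$. Their norms
for these gauges are at most $e^{C(1+\tau)}\,O(e^{-A\varrho})$.
Since $\varrho\ge\tau/3-C$ and $A$ is arbitrary,
$N^a/N^{a+1}=1+O(e^{-\tau})$. We conclude by (G3).
\end{proof}

We will allow a gauge on $E$ to be undefined at a bounded number of
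points. Such a point $v$ is a \emph{moderate puncture} if near it
\begin{equation}\label{eq:moderate}
N(s)\,\le\,A_w\,|x_v|^{-C}\max_i|\ell_{v,i}(s)|\,|x_v|^{-w_{v,i}} .
\end{equation}
Here $C$ is fixed, while $A_w$ may depend on all the data. The
model $\|\cdot\|_0$ satisfies \eqref{eq:moderate} at every $v$,
because its bases are fixed and $U_0$ is at finite distance from
$U^0$.

\begin{cor}\label{cor:ring}
Let $\lambda\to\infty$ and let $R$ be fixed. On the ring
$|t-\lambda|<R$ the bundle $E$ has a gauge of bounded cost with
boundedly many moderate punctures. In the coordinate $e^\lambda x$,
its ratio to $\|\cdot\|_\lambda$ is bounded above and below on
compact sets avoiding the limit points of $\Sigma$.
\end{cor}

\begin{proof}
Decompose a slightly larger ring into thick pieces and lateral
necks for $U_\lambda$. Write each non-zero difference of sheets as
in \eqref{eq:monomial}. If $q\ne0$, cut the neck at the circle
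$|\kappa e^{q\zeta}|=1$. Add the parts of bounded length to the
thick pieces. On each remaining neck, every difference is either
bounded or has inverse $o(1)$. So after trimming there is a coarse
block structure.

On a finite neck apply Proposition~\ref{prop:neck} from both ends,
and glue the results on the middle third by (G2). On an infinite
neck apply it from the finite end; the puncture is then moderate.
On the discs covering the thick pieces use the model. Finally, glue
by (G1).
\end{proof}

\subsection{Gauges near a point}

Let $a_{\lambda,j}(x)=\sum_ma_{\lambda,j,m}x^m$ be the $j$-th
elementary symmetric function of the $r(r-1)$ differences
$x(\phi_i-\phi_{i'})/dx$ of sheets of $U_\lambda$, with
$a_{\lambda,0}=1$. These germs lie in a fixed finite dimensional
space. After rescaling $x$, there is thus a fixed $m_0$ such that
\begin{equation}\label{eq:tail}
\sum_{m>m_0}|a_{\lambda,j,m}x^m|\le
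C|x|^{m_0+1}\max_{m\le m_0}|a_{\lambda,j,m}|
\qquad\text{for }|x|\le1 .
\end{equation}
For $t\ge0$ define
$$
\psi_\lambda(t):=\max_{j,\ m\le m_0}
\big(\log|a_{\lambda,j,m}|-mt\big).
$$
This function is convex and piecewise affine, with slopes in
$\{-m_0,\dots,0\}$. Up to $O(1)$, it is the maximum over the circle
$|x|=e^{-t}$ of the sum of $\log^+$ of the moduli of the
differences. Apply Corollary~\ref{cor:sheets} on a nearby circle
which stays away from $\Sigma$. We obtain, for all $t\ge0$,
\begin{equation}\label{eq:psi}
|\psi_\lambda(t)-\psi_{\lambda'}(t)|\,\le\,
C\log\big(2+|\lambda-\lambda'|\big).
\end{equation}

\begin{lem}\label{lem:affine}
If $\psi_\lambda$ is affine on an interval whose length tends to
infinity (or is infinite), then $U_\lambda$ has a coarse block
structure on the corresponding trimmed annulus.
\end{lem}

\begin{proof}
A term of $\psi_\lambda$ with a different slope is at most
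$\psi_\lambda-\varrho$ on the interval. Let $j$ be the least index
having a term which equals $\psi_\lambda$ minus a bounded constant.
By \eqref{eq:tail}, after trimming, the quotient
$a_{\lambda,i}/a_{\lambda,j}$ is $o(1)$ for $i<j$ and $O(1)$ for
$i>j$. So exactly $j$ differences have inverse $o(1)$, and the
others are bounded. Having bounded difference is then an
equivalence relation on the sheets. Its classes vary continuously,
and their means are single-valued on the cover of degree $r!$.
\end{proof}

\begin{thm}\label{thm:local}
On a fixed disc around $p$, the bundle $E$ has a gauge of bounded
cost with boundedly many moderate punctures. Its ratio to
$\|\cdot\|_0$ is bounded above and below on each fixed compact
subset of the punctured disc, once the index is large.
\end{thm}

\begin{proof}
Colour each integer $\lambda\ge0$ by the right slope of
$\psi_\lambda$ at $t=\lambda$. Let the first interval run from $0$
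to the last integer with the colour of $0$. Start the second
interval at the next integer, and continue in the same way. This
gives at most $m_0+1$ consecutive intervals. The two ends of a
finite one have the same colour. In the last one, which is
infinite, the initial colour recurs infinitely often.

Let $[\lambda,\lambda']$ be one of them, with length $L\to\infty$
and colour $m$. On it the slopes of $\psi_\lambda$ are integers
$\ge m$, and those of $\psi_{\lambda'}$ are integers $\le m$. By
\eqref{eq:psi}, $\psi_\lambda$ is affine on
$[\lambda,\lambda'-C\log L]$ and $\psi_{\lambda'}$ is affine on
$[\lambda+C\log L,\lambda']$.

By Lemma~\ref{lem:affine}, the central case of
Proposition~\ref{prop:neck} applies to $U_\lambda$ from the left
end and to $U_{\lambda'}$ from the right end. On the middle third
the two gauges have ratio $e^{O(L)}$, by \eqref{eq:models}. We glue
them by (G2).

On the infinite interval $[\lambda,\infty)$ the same argument shows
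that $\psi_\lambda$ is affine, and we use $U_\lambda$ alone. By
\eqref{eq:models}, the resulting gauge is at most
$A_we^{Ct}\|\cdot\|_0$. So $p$ is a moderate puncture.

The first interval of unbounded length starts at a bounded
$\lambda$. So \eqref{eq:models} gives the comparison with
$\|\cdot\|_0$ on compact subsets of a fixed punctured disc. What
remains uncovered in that disc is a bounded number of rings of
bounded length, each at a depth $\lambda\to\infty$. On these we use
Corollary~\ref{cor:ring}, with $R$ so large that the rings overlap
the adjacent necks in collars free of limit points of $\Sigma$. On
these collars the ratios are bounded by \eqref{eq:models}, and (G1)
applies.
\end{proof}

\section{The subspace theorem}

\begin{prop}\label{prop:adm}
There is a constant $C$ such that $\delta_w(s)\le C$ for all
admissible $w$ and all $s\ne0$.
\end{prop}

\begin{proof}
Consider a sequence of pairs $(w,s)$. Let $Z\subset X$ be the
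finite set formed by the limit points of $\Sigma$ for $U_0$, and by
the points where one of the fixed bases for $U_0$ has a pole or
degenerates. Among these bases we include those given by
Lemma~\ref{lem:lists}(2).

Near each point of $Z$ use Theorem~\ref{thm:local}. By
Lemma~\ref{lem:disc}, the rest of $X$ is covered by fixed discs on
which $\|\cdot\|_0$ is a gauge of cost zero. By (G1) we get a gauge
$N$ on $E$ of bounded cost, with boundedly many moderate punctures,
among which are the points of $S$.

Let $m_v$ be the term of $\delta_w(s)$ at $v$. Let $g_v(\rho)$ be
the mean of $\log N(s)$ over the circle $|x_v|=e^\rho$. As
$\rho\to-\infty$ we have $g_v(\rho)\le(m_v-C_v)\rho+\text{const}$,
where $C_v=C$ at the punctures and $C_v=0$ elsewhere. The negative
part of $g_v''$ has finite mass. So $g'_v$ has a limit at
$-\infty$, and this limit is at least $m_v-C_v$.

Apply Green's formula outside small discs around the punctures and
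the zeros and poles of $s$. It shows that $2\pi\sum_vg_v'(-\infty)$
is at most the cost of $N$. Hence $\sum_vm_v\le C$.
\end{proof}

\begin{thm}[twisted heights]\label{thm:twisted}
There exist a constant $C$ and a finite set $\mathcal W$ of
non-zero subspaces of $V$ such that, for every system of weights
$w$ and every $s\neq0$:
\begin{enumerate}
\item $\delta_w(s)\le-\mu_{\min}(V)+C$, and
\item $\delta_w(s)\le-\mu(V)+C$, unless all the forms in some
$W\in\mathcal W$ vanish at $s$.
\end{enumerate}
\end{thm}

\begin{proof}
We use induction on $r$; the case $r=1$ is the product formula.
Adding a constant to all the weights at one point changes both
sides equally. A bounded change of $w$ changes them by bounded
amounts. So we may assume that $\deg V=0$ and that none of the sums
in Definition~\ref{def:adm} vanishes. If $V$ is semistable,
Proposition~\ref{prop:adm} applies.

Otherwise consider $V_1\ne V$. A subspace whose Pl\"ucker
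coordinates have the same vanishing pattern has the same dimension
and degree, and so it equals $V_1$. Hence only finitely many
subspaces $V_1$ occur as $w$ varies. Bases of $V_1$ and $V/V_1$
adapted to the induced filtrations can also be taken from a finite
list. A vector of weight $t$ in such a basis is a fixed
combination, or the image of a fixed combination, of forms
$\ell_{v,i}$ with $w_{v,i}\ge t$.

Regard $s$ as a functional on $V$. If $s|_{V_1}\ne0$, it follows
that
$$
\delta_w(s)\le\delta_w(s|_{V_1})+C\le-\mu(V_1)+C ,
$$
by induction and the semistability of $V_1$. This implies (1) and
(2), with $\mathcal W$ the set of all the $V_1$. If $s|_{V_1}=0$,
the same comparison with the functional induced on $V/V_1$ gives
(1).
\end{proof}

Finally, we obtain the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Exclude the kernels of the $\ell_{v,i}$ and the annihilators of the
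members of $\mathcal W$. Given $s$, take
$w_{v,i}=\ord_v\ell_{v,i}(s)$ for $v\in S$. Then
$$
\delta_w(s)=\sum_{v\notin S}\ord_vs=-h(s)-\sum_{v\in S}\ord_vs,
\qquad r\mu(V)=\sum_{v\in S}\sum_i\ord_v\ell_{v,i}(s).
$$
Theorem~\ref{thm:twisted}(2) is the required inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $K$ be the Galois closure over $\C(x)$ of the field generated
by the $f_i$. The given expansions determine a place of $K$. At its
conjugates we use the conjugate linear forms and the same weights.
All weights below are to be multiplied by the ramification index.
The data are then Galois invariant, so $V_1$ is defined over
$\C(x)$. It is enough to test semistability on such rational
subspaces.

a) Put $L=\sum f_iX_i$ and $a=\ord_0L(P)$, and write
$a=\sum d_i+(m+1)\kappa$. We may assume that $\kappa>0$. Over $0$
give $L$ the weight $a$ and $X_1,\dots,X_m$ the weight $0$. Over
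$\infty$ give $X_i$ the weight $-d_i-\kappa$. Then $\deg V=0$.

By linear independence, a proper rational subspace does not contain
$L$. So its degree is $\le0$, and $V$ is semistable. On the other
hand $\delta_w(P)\ge[K:\C(x)]\,\kappa$. By
Theorem~\ref{thm:twisted}(1), $\kappa$ is bounded.

b) We may assume that $P_i$ is the polynomial part of $Qf_i$. Put
$a_i=\ord_\infty(Qf_i-P_i)\ge1$ and $d=\deg Q$, and write
$\sum a_i=d+(m+1)\kappa$. We bound $\kappa$ from above by induction
on $m$, the case $m=0$ being trivial. If some $a_i<\kappa$, then
$\sum_{j\neq i}a_j>d+m\kappa$ and the induction hypothesis applies.

Otherwise, over $\infty$ give $L_i=f_iX_0-X_i$ the weight
$a_i-\kappa\ge0$, and give $X_0$ the weight $-d-\kappa$. Then
$\deg V=0$. The span of the $L_i$ contains no non-zero rational
form. So each non-zero rational subspace has a non-zero Pl\"ucker
coordinate involving $X_0$, and its degree is $\le0$. Again $V$ is
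semistable and $\delta_w(Q,P_1,\dots,P_m)\ge[K:\C(x)]\,\kappa$. We
conclude as before.
\end{proof}

\begin{rem}
The constants depend on $X$, $S$ and the linear forms. They are
obtained by compactness, and the proof gives no explicit bound for
them in terms of the heights of the forms.
\end{rem}

\end{document}
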